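\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{notation}{Notation}
\newtheorem{rem}{Remark}[section]

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Compactifying rational singularities]{Compactifying rational singularities, and gaps in section rings}
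\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Can a variety with rational singularities be completed without creating worse ones? We show that it can in dimension at most three, and that in general it cannot in any higher dimension. The obstruction comes from an ample line bundle which has no global sections but becomes very ample in a limit.

All varieties here are integral and defined over $\bbC$. Let $U$ be a dense open subset of a variety $X$, and assume that $U$ has rational singularities. A \emph{rationalification} of $(X,U)$ is a proper birational morphism $Y\to X$, an isomorphism over $U$, such that $Y$ has rational singularities. Koll\'ar conjectured that one always exists. The conjecture is recorded by Berquist \cite{Be}, who notes that it was open even for a normal threefold whose singularities along a curve are rational except at one point.

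The corresponding statement is true for several neighboring classes. For smooth $U$ it is Hironaka's theorem. \v Cesnavi\v cius \cite{Ce}, building on work of Faltings and Kawasaki \cite{Ka}, constructed Cohen--Macaulay modifications which preserve the Cohen--Macaulay locus; see also MacBrough \cite{Ma} for normal Cohen--Macaulay models. The minimal model program \cite{BCHM} proves Koll\'ar's conjecture when $U$ is klt, and hence when $U$ is Gorenstein. Log canonical closures were constructed by Hacon and Xu \cite{HX}. We settle the conjecture in every dimension.

\begin{thm}\label{main}
Koll\'ar's conjecture holds for varieties of dimension $d$ if and only if $d\le 3$.
\end{thm}

The negative half follows from a stronger statement. It shows that ``Gorenstein'' cannot be relaxed to ``$\bbQ$-Gorenstein'' above, and that it does not help to drop the requirement that $Y$ dominate a given model.

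\begin{thm}\label{examples}
\begin{enumerate}
\item There is a normal affine $\bbQ$-Gorenstein fourfold $X$, smooth outside a curve and with rational singularities outside one point $x$, such that $(X,X\setminus\{x\})$ has no rationalification.
\item For every $d\ge4$ there is an affine $\bbQ$-Gorenstein variety of dimension $d$ with rational singularities which is not an open subset of any complete variety with rational singularities.
\end{enumerate}
\end{thm}

In algebraic terms, the local ring $(A,\fm)$ of $X$ at $x$ has rational singularities on its punctured spectrum, yet there is no $\fm$-primary ideal $I$ for which the normalization of $\Proj A[It]$ has rational singularities.

Our method resembles one of Hyry and Smith \cite{HS}. To compute a graded core, they blow up the ideal generated by one large graded piece of a section ring. This blow-up is the graph of the projection from the vertex of the cone. They show by duality that its canonical module records the \emph{gaps} of the ring, that is, the degrees in which there are no sections. A question about sections thus becomes a question about a birational model.

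We work on an arbitrary compactification $Y$ of a family of cones. The graph of the projection has fibers of small dimension over $Y$, so its top cohomology detects sections of a line bundle on the limit fiber. The new point is that this graph has rational singularities once the target of the projection has been blown up. Its cohomology is then an invariant of the singularities of $Y$. Gaps also govern the positive result: in dimension three, the valuations to be extracted are read off from the gaps of certain semigroups.

Section 2 collects standard facts. Section 3 proves the obstruction, Theorem \ref{obstruction}, and deduces Theorem \ref{examples}. Section 4 treats threefolds, and Section 5 lists some open questions.

\section{Rational Singularities and Cones}

A normal variety $Y$ has \emph{rational singularities} if $R^i\pi_*\cO_W=0$ for all $i>0$, where $\pi\colon W\to Y$ is a resolution.

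\begin{notation}[Families of cones]\label{cones}
Let $S$ be a smooth affine curve and let $F\to S$ be a smooth projective morphism with connected fibers $F_s$ of dimension $n\ge1$. Let $D$ be an ample $\bbQ$-divisor on $F$ whose fractional part has smooth support. Set
$$
R=\bigoplus_{k\ge0}H^0(F,\cO_F(\fl{kD})),\qquad X=\Spec R,\qquad
V=\Spec_F\bigoplus_{k\ge0}\cO_F(\fl{kD}).
$$
The \emph{vertex curve} $C\cong S$ is the subvariety of $X$ defined by $R_{>0}$.
\end{notation}

\begin{prop}[Standard facts]\label{facts}
\begin{enumerate}
\item Toroidal singularities are rational, and so are finite quotients of rational singularities. If $Y$ has rational singularities, so do the components of a general fiber of any dominant morphism from $Y$.
\item Let $\pi_j\colon W_j\to Z$, for $j=1,2$, be proper morphisms from varieties with rational singularities which are birational over $Z$. If line bundles $\cA_j$ on $W_j$ have isomorphic pullbacks to a common resolution, then $R^i\pi_{1*}\cA_1\cong R^i\pi_{2*}\cA_2$ for all $i$.
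\item A rational map from a variety with rational singularities to an abelian variety is a morphism.
\item If $U$ is klt, then $(X,U)$ has a rationalification.
\item In Notation \ref{cones}, $X$ is a normal variety, and $V\to X$ is proper and an isomorphism outside $C$. The variety $V$ has toroidal singularities and is birational over $F$ to $F\times\bbP^1$.
\end{enumerate}
\end{prop}

\begin{proof}
The first sentence of (1) is a case of Boutot's theorem \cite{Bo}. The second follows by applying generic smoothness and generic base change to a resolution. For (2), compute on the common resolution, using the projection formula.

For (3), let $\pi$ be a resolution on which the map is defined. By the exponential sequence, $R^1\pi_*\cO=0$ implies $R^1\pi_*\bbZ=0$. So on each fiber of $\pi$ the map lifts to the universal cover of the abelian variety, and is constant.

For (4), we may assume that $X$ is normal. Take a log resolution $W\to X$ with reduced exceptional divisor $E$, and let $Y$ be the log canonical model of $(W,(1-\epsilon)E)$ over $X$, which exists by \cite[Theorem 1.2]{BCHM}. It underlies a klt pair, so it has rational singularities \cite[Theorem 5.22]{KM}. For small $\epsilon>0$, the divisor $K_W+(1-\epsilon)E$ is, over $U$, the pullback of $K_U$ plus an effective exceptional divisor. Hence $Y\to X$ is an isomorphism over $U$.

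Part (5) is Demazure's construction \cite{De,Wa}. The variety $V$ is finite over the total space of a negative line bundle, and it is locally defined by monomials in the fiber coordinate and an equation of the fractional part of $D$.
\end{proof}

\section{The Main Theorem}

Keep Notation \ref{cones} and fix a point $0\in S$. We will prove the following.

\begin{thm}\label{obstruction}
Assume that for some $k\ge0$ the restriction of
$$
\cA=\omega_{F/S}\otimes\cO_F(-\fl{kD})
$$
to $F_0$ is generated by global sections. Let $U$ be the part of $X$ over $S\setminus\{0\}$. Let $Y$ be any variety over $S$ containing $U$ as an open $S$-subscheme, and let $y$ be a point over $0$ in the closure of $C\cap U$. Then
$$
(R^n\pi_*\cO_W)_y\ne0
$$
for every resolution $\pi\colon W\to Y$. In particular, $Y$ does not have rational singularities at $y$.
\end{thm}

The first step is to find a model of the projection $Y\dashrightarrow F$ whose graph has the same cohomology as a resolution.

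\begin{lem}\label{graph}
Let $\bar F$ be a projective variety, and let $\bar Y$ be a complete variety with a birational map to $\bar F\times\bbP^1$. Then there are birational morphisms of complete varieties $B\to\bar F$ and $\pi\colon W\to\bar Y$, where $W$ has rational singularities, such that the induced map $q\colon W\to B$ is a morphism and
$$
R^i\mu_*\cO_W=0\quad\text{for } i>0,\qquad\text{where }\mu=(\pi,q)\colon W\to\bar Y\times B.
$$
\end{lem}

\begin{proof}
We use the following result of Abramovich and Karu \cite[Theorem 2.1 and Proposition 4.4]{AK}. A surjective morphism of complex projective varieties with geometrically integral generic fiber can be made equidimensional by projective birational modifications of source and target, with the new target smooth and the new source toroidal. Apply this to a projective model of $\bar Y$ which maps to both $\bar Y$ and $\bar F$. We obtain $q\colon W\to B$ with $B$ smooth, $W$ toroidal, and all fibers of dimension one.

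Since $W$ is birational over $B$ to $B\times\bbP^1$, Proposition \ref{facts}(2) gives $R^1q_*\cO_W=0$. The fibers of $\mu$ lie in those of $q$, so $R^i\mu_*\cO_W=0$ for $i\ge2$.

Let $r\colon\mu(W)\to B$ be the projection. Its fibers have dimension at most one, so the Leray spectral sequence gives an exact sequence
$$
0=R^1q_*\cO_W\longrightarrow r_*R^1\mu_*\cO_W\longrightarrow R^2r_*(\mu_*\cO_W)=0.
$$
A closed point in the support of $R^1\mu_*\cO_W$ is the image of an irreducible component of a fiber of $q$. This support is therefore quasi-finite over $B$, hence finite over $B$. So the vanishing of $r_*R^1\mu_*\cO_W$ forces $R^1\mu_*\cO_W=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Let $\bar S$ be the smooth completion of $S$. Choose completions $\bar Y\to\bar S$ and $\bar F\to\bar S$, with $\bar F$ smooth and projective, and extend $\cA$ to a line bundle on $\bar F$. We write $\cA$ for its pullbacks as well. Take $W$, $B$ and $\mu$ as in Lemma \ref{graph}. By Proposition \ref{facts}(2), we may use this $W$ in place of a resolution.

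The map $\mu$ factors through $\bar Y\times_{\bar S}B$, and the projection
$$
p\colon\bar Y\times_{\bar S}B\longrightarrow\bar Y
$$
has fibers of dimension $n$. Thus $R^np_*$ is right exact on coherent sheaves. Set $\cE=\mu_*\cO_W$. By Lemma \ref{graph} and the projection formula,
\begin{equation}\label{compare}
R^np_*\cE=R^n\pi_*\cO_W,\qquad R^np_*(\cE\otimes\cA)=R^n\pi_*\cA.
\end{equation}

Suppose that $(R^n\pi_*\cO_W)_y=0$. Let $t$ be a local parameter of $S$ at $0$. Because $\cA|_{F_0}$ is globally generated, $(\cE\otimes\cA)/t(\cE\otimes\cA)$ is a quotient of a finite direct sum of copies of $\cE$, over a neighborhood of $0$. Right exactness and (\ref{compare}) give
$$
(R^n\pi_*\cA)_y/t\,(R^n\pi_*\cA)_y=0.
$$
By Nakayama's Lemma, $(R^n\pi_*\cA)_y=0$.

On the other hand, Proposition \ref{facts}(2) allows us to compute $R^n\pi_*\cA$ over $U$ on the model $V$. There it is the sheaf associated to the $R$-module
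$$
H^n(V,\cA)=\bigoplus_{j\ge0}H^n\bigl(F,\cA\otimes\cO_F(\fl{jD})\bigr),
$$
which is supported on $C$. The summand for $j=k$ is $H^n(F,\omega_{F/S})\cong H^0(S,\cO_S)$, so the support is all of $C$. Hence the support of $R^n\pi_*\cA$ contains $C\cap U$, and being closed it contains $y$. This is a contradiction.
\end{proof}

\begin{rem}
If $U$ has rational singularities, then the degree $k$ in Theorem \ref{obstruction} must be a gap of $R$. Indeed, if $R_k\ne0$, then $\cO_{F_0}(\fl{kD})$ has a non-zero section, and multiplying by a section of $\cA|_{F_0}$ gives a section of $\omega_{F_0}$. Then $H^n(F_s,\cO_{F_s})\ne0$ for all $s$, so the singularities of $U$ are not rational.
\end{rem}

We now construct a ring with a gap in degree one to which the theorem applies.

\begin{proof}[Proof of Theorem \ref{examples}]
Take the $36$ points in which two general plane sextics meet. Since $h^0(\bbP^2,\cO(7))=36$, a general set of $36$ points lies on no septic. Join the special configuration to a general one by a line in $(\bbC^2)^{36}$, and pull back to an open subset $S$ of an elliptic curve $\bar S$. Shrinking $S$, we get a family of $36$ distinct points which is the special configuration at $0\in S$, and lies on no septic for $s\ne0$. We will shrink $S$ around $0$ as needed; in particular we assume that $S$ is affine and $\omega_S$ is trivial.

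Let $F\to S$ be the blow-up of $\bbP^2\times S$ along these sections. Write $H$ for the class of a line, $E$ for the total exceptional divisor, and
$$
K=-3H+E,\qquad A=7H-E.
$$
For $s\ne0$, evaluation of septics at the $36$ points is bijective. Therefore
\begin{equation}\label{acyclic}
H^i(F_s,A)=0\qquad\text{for all } i \text{ and all } s\ne0.
\end{equation}

The pencil of sextics embeds $F_0$ in $\bbP^2\times\bbP^1$ as a divisor of bidegree $(6,1)$. Under this embedding $A|_{F_0}=\cO(1,1)$ and $K|_{F_0}=\cO(3,-1)$. So $A|_{F_0}$ is very ample, and we may assume that $A$ is ample. The restriction sequence shows that
\begin{equation}\label{vanish}
H^i(F_0,\cO(a,b))=0\qquad\text{for } i>0,\ a\ge4,\ b\ge0.
\end{equation}
The class $10A-2K$ restricts to $\cO(4,12)$. By (\ref{vanish}), a smooth member of this very ample system on $F_0$ extends to a divisor $\Delta\sim10A-2K$ on $F$, which we may assume smooth. Set
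$$
D=K-A+\tfrac12\Delta.
$$
Then $2D\sim8A$, so $D$ is ample, and
$$
\fl{2jD}\sim8jA,\qquad\fl{(2j+1)D}\sim K+(8j-1)A.
$$
Let $X$ be the associated fourfold, and let $x$ be the point of $C$ over $0$.

We claim that $H^i(F_s,\fl{kD})=0$ for all $i>0$, $k\ge0$ and $s\ne0$. For $k=0$ this holds because $F_s$ is a rational surface. For $k=1$ it is Serre dual to (\ref{acyclic}). For $k\ge2$, the restriction of $\fl{kD}$ to $F_0$ is $\cO(8j,8j)$ or $\cO(8j+2,8j-2)$ with $j\ge1$, so (\ref{vanish}) applies. Relative Serre vanishing covers all but finitely many $k$, and semicontinuity covers the others after we shrink $S$. This proves the claim. Consequently $H^i(V,\cO_V)$ is supported at $x$ for $i>0$, and $X\setminus\{x\}$ has rational singularities.

The variety $X\setminus C$ is a double cover of the $\bbC^*$-bundle of $\cO_F(2D)$, branched along the preimage of $\Delta$. So it is smooth, and twice its canonical class is the pullback of $2K+\Delta\sim10A$. The pullback of $8A\sim2D$ is trivial. Thus $8K_X\sim0$, and $X$ is $\bbQ$-Gorenstein.

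Since $K-\fl{D}=A$, Theorem \ref{obstruction} applies with $k=1$. If $Y\to X$ is proper and an isomorphism over $X\setminus\{x\}$, then the closure of $C\cap U$ in $Y$ has a point over $x$. This proves (1).

For (2), let $Z^\circ$ be a dense affine open subset of an abelian variety $Z$ of dimension $d-4$. Suppose that $U\times Z^\circ$ is open in a complete variety $Y$ with rational singularities. By Proposition \ref{facts}(3), the projection extends to a morphism $Y\to\bar S\times Z$. By Proposition \ref{facts}(1), a general fiber over $Z$ gives a completion of $U$ which has rational singularities and maps to $\bar S$. In it, the closure of $C\cap U$ has a point over $0$. This contradicts Theorem \ref{obstruction}.
\end{proof}

\section{Threefolds}

This section proves the positive half of Theorem \ref{main}.

\begin{thm}\label{three}
If $\dim X\le3$ and $U\subset X$ is a dense open subset with rational singularities, then $(X,U)$ has a rationalification.
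\end{thm}

The theorem reduces to a local statement.

\begin{prop}\label{local}
Let $x$ be a point of a normal threefold $X$, let $C$ be a curve which is smooth at $x$, and let $\tau\in\cO_{X,x}$ restrict to a uniformizer of $C$. Assume that near $x$ the locus $\{\tau\ne0\}$ has rational singularities, with singular set $C\setminus\{x\}$. Then there is an $\fm_x$-primary ideal whose blow-up has the following properties near the point over $x$ on the strict transform of $C$: its singularities are rational, and they are klt at all codimension two points other than the generic point of that strict transform.
\end{prop}

\begin{proof}[Proof of Theorem \ref{three}]
We may replace $X$ by normalized blow-ups centered outside $U$. Let $\Theta$ be the closure of the singular locus of $U$. If $\dim X\le2$, then $\Theta\subset U$ and it suffices to resolve $X\setminus\Theta$.

Let $\dim X=3$. The set $\Theta\setminus U$ is finite, and after blowing up points we may assume that $\Theta$ is a smooth curve at each $x\in\Theta\setminus U$. Choose $\tau\in\cO_{X,x}$ restricting to a uniformizer of $\Theta$. Choose also $h\in\cO_{X,x}$ which vanishes on $X\setminus U$ and has finite order $a$ on $\Theta$. Blow up the $\fm_x$-primary ideal $(\tau^{a+1})+I_\Theta$. Near the new point of $\Theta$, the function $h/\tau^a$ is a unit, and the complement of $U$ is exactly $\{\tau=0\}$.

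Now apply Proposition \ref{local} at each point of $\Theta\setminus U$. On the resulting model there is an open set $U'\supset U\cup\Theta$ with rational singularities such that $U'\setminus\Theta$ is klt in codimension two. After removing finitely many points outside $U\cup\Theta$, we may assume that $U'\setminus\Theta$ is klt. Apply Proposition \ref{facts}(4) to $(X\setminus\Theta,\,U'\setminus\Theta)$, and glue the result to $U'$.
\end{proof}

To prove Proposition \ref{local}, we degenerate the transversal surface singularity to a union of cones over rational curves. These curves are indexed by a tree.

\begin{notation}[The tree]\label{tree}
Take a log resolution of $(X,\tau)$ which is an isomorphism over the smooth part of $\{\tau\ne0\}$, and base change it to $R^\flat=\widehat{\cO}_{X,x}$. Adjoin $t=\tau^{1/e}$, where $e$ is divisible by all multiplicities of $\tau$ on the resolution, and normalize. We get $W\to\Spec R$, with an action of the group $G$ of $e$-th roots of unity, and $R^G=R^\flat$.

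The ring $R[1/t]$ is \'etale over $R^\flat[1/\tau]$. Its only singular point is a rational surface singularity $\fp$, and $R/\fp=\bbC[[t]]$. Let $E=\sum E_i$ be the reduced divisor on $W$ made of the components dominating $V(\fp)$. A star denotes the locus $t\ne0$. At a closed point of $E$, the completed local ring of $W$ has one of these forms:
\begin{enumerate}
\item[(a)] $\bbC[[z,u,t]]$, with $E=V(z)$;
\item[(b)] $\bbC[[z,u,t]]$, with $E=V(zu)$;
\item[(c)] $\bbC[[z,u,u',t]]/(uu'-t^n)$, with $E=V(z)$.
\end{enumerate}
This is the usual normalization of $t^e=\tau$ when $\tau$ is a monomial in one or two coordinates.

Thus $E_0=E\cap V(t)$ is a reduced nodal curve. It is a flat limit of $E^*$, which is connected of arithmetic genus zero. So $E_0$ is a union of smooth rational curves $L_\alpha$ whose dual graph $T$ is a tree. Call an edge \emph{horizontal} or \emph{vertical} according as its node $p_{\alpha\beta}$ has type (b) or (c).

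Let $E_{i(\alpha)}$ be the component containing $L_\alpha$, and set $b_\alpha=-E_{i(\alpha)}\cdot L_\alpha$. The vertices with $i(\alpha)=i$ form a subtree $T_i$ with vertical edges. The curve $E_i^*$ is a projective line over $\bbC((t))$ with self-intersection $-\sum_{\alpha\in T_i}b_\alpha$, and contracting each $T_i$ gives the dual graph of $E^*$.

The two branches at a node lie over different components of the original normal crossing divisor. So $G$ inverts no edge of $T$, and therefore fixes a vertex. Replacing $e$ by $le$ multiplies the integers $n$ in (c) by $l$, and changes neither $T$ nor the $b_\alpha$.
\end{notation}

We will use one fact about the rational singularity $\fp$. If $Z$ is an exceptional cycle with $Z\cdot E_i^*\le0$ for all $i$, then
\begin{equation}\label{lipman}
H^1(W^*,\cO(-Z-E))=0\qquad\text{and}\qquad H^1(W^*,\cO(-Z-E_i))=0.
\end{equation}
For $Z=0$ this holds because $H^1(W^*,\cO)=0$ and the regular functions on $E^*$ and $E_i^*$ are constant. The general case follows because $\cO_{W^*}(-Z)$ is globally generated \cite[Theorem 12.1]{Li} and $H^1$ is right exact on $W^*$.

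A \emph{system of slopes} is a family of rational numbers $s_{\alpha\beta}$, indexed by ordered pairs of adjacent vertices, such that $s_{\alpha\beta}=1/s_{\beta\alpha}>0$ on horizontal edges and $s_{\alpha\beta}=-s_{\beta\alpha}$ on vertical edges. Put $\delta_\alpha=b_\alpha-\sum_\beta s_{\alpha\beta}$. Since $T$ is a tree, there are positive integers $m_i$ with $m_{i(\beta)}=s_{\alpha\beta}\,m_{i(\alpha)}$ on all horizontal edges. The cycle $Z=\sum m_iE_i$ then satisfies
\begin{equation}\label{degree}
Z\cdot E_i^*=-m_i\sum_{\alpha\in T_i}\delta_\alpha.
\end{equation}
Once a root of $T$ is chosen, define for a vertex $\beta$ with parent $\alpha$
$$
d_\beta(k)=kb_\beta-\sum_{\gamma\text{ child of }\beta}\ce{ks_{\beta\gamma}}-\bigl(\fl{ks_{\beta\alpha}}+1\bigr).
$$
For the root, omit the last parenthesis.

\begin{lem}\label{slopes}
There are a $G$-fixed root, a $G$-invariant system of slopes, and a subtree $T'$ containing the root, such that for all integers $k\ge0$:
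\begin{enumerate}
\item if $\beta\in T'$, then $\delta_\beta>0$ and $d_\beta(k)\ge-1$;
\item if $\beta\notin T'$, then $\delta_\beta=0$ and $d_\beta(k)=-1$.
\end{enumerate}
\end{lem}

We postpone the proof to the end of the section.

\begin{proof}[Proof of Proposition \ref{local}]
Fix slopes as in Lemma \ref{slopes}, and scale the $m_i$ so that every $m_{i(\alpha)}s_{\alpha\beta}$ is an integer. Define integers $c_\alpha$, equal to zero at the root, by the rules $c_\beta=c_\alpha$ on horizontal edges and $c_\beta=c_\alpha+n\,m_{i(\alpha)}s_{\alpha\beta}$ on vertical edges, with $n$ as in (c). Enlarging $e$, we may assume that $\prod m_i$ divides every $c_\alpha$. Let $N$ be a large multiple of $\prod m_i$, and set
$$
r_\alpha=(N-c_\alpha)/m_{i(\alpha)}\in\bbZ_{>0}.
$$

\emph{Step 1: a toroidal model.} At the generic point of $L_\alpha$, the scheme $W$ has regular parameters $t$ and $z$, where $z$ is an equation of $E$. Let $v_\alpha$ be the monomial valuation with $v_\alpha(t)=1$ and $v_\alpha(z)=r_\alpha$. Let $\cR\subset\cO_W[1/t]$ be the subsheaf whose sections over an open set satisfy $v_\alpha\ge0$ for every $L_\alpha$ meeting that set. It is $G$-invariant. Put $W'=\Spec_W\cR$.

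Let $p$ be a closed point of $L_\alpha$. Choose the coordinates in (a)--(c) so that $E_{i(\alpha)}=V(z)$ and $u$ is a coordinate on $L_\alpha$. Write $m=m_{i(\alpha)}$. Put $s=s_{\alpha\beta}$ if $p=p_{\alpha\beta}$, and $s=0$ if $p$ is not a node. On a monomial $z^ku^at^c$ we have
\begin{equation}\label{values}
v_\alpha=kr_\alpha+c,\qquad
v_\beta-v_\alpha=\begin{cases}r_\beta(a-ks)&\text{in case (b),}\\ n(a-ks)&\text{in case (c).}\end{cases}
\end{equation}
The monomial $g=z^mu^{ms}t^{c_\alpha}$ is unchanged when $\alpha$ and $\beta$ exchange roles. It defines a Cartier divisor near $p$, so up to a unit we may regard it as a rational function. By (\ref{values}), $v_\alpha(g)=v_\beta(g)=N$. The cone of monomial valuations at $p$ satisfying $v(g)\ge Nv(t)$ is spanned by the branches of $E$ together with $v_\alpha$ and, at a node, $v_\beta$. Hence $\cR_p$ is the normalization of $\cO_{W,p}[g/t^N]$. Away from $E_0$ we have $\cR=\cO_W[1/t]$. So $W'$ has toroidal singularities.

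\emph{Step 2: contraction.} The functions $g$ are local generators of a line bundle $\cM$ on $E$ which extends $\cO_{E^*}(-Z)$. Its degree on $L_\alpha$ is $m_{i(\alpha)}\delta_\alpha\ge0$. As $E_0$ is a tree of rational curves, $\cM$ is globally generated. By (\ref{degree}) and (\ref{lipman}), finitely many generators lift to sections $f_j\in H^0(W^*,\cO(-Z))\subset R[1/t]$. Near each closed point $p\in E$ we can then write
$$
f_j=g\,(h_j+t^{-c}\epsilon_j),
$$
where the $h_j$ generate the unit ideal of $\cO_{W,p}$ and the $\epsilon_j$ lie in the ideal $I_E$ of $E$. The integer $c\ge0$ can be taken independent of $p$ and of $N$. Choose $l\ge1$ with $(tI_E)^l\subset\fp\cO_W\subset I_E$. Set $c'=l(c+2)$ and
$$
B_0=R\bigl[\fp/t^{c'},\,f_j/t^N\bigr].
$$

We claim that for $N\gg0$ the normalization of $\cO_W B_0$ is $\cR$. It suffices to compare the valuations $v$ which are non-negative on $\cO_{W,p}$, for a closed point $p$, and have $v(t)>0$. If $p\notin E$, neither algebra is non-negative for $v$. Let $p\in E$. The inequality $v(\fp)\ge c'v(t)$ implies $v(I_E)\ge(c+1)v(t)$, and so $\min_jv(f_j)=v(g)$. Conversely, $g$ divides a fixed power of $tI_E$, so for $N\gg0$ the inequality $v(g)\ge Nv(t)$ implies $v(\fp)\ge c'v(t)$. Thus $v$ is non-negative on $B_0$ exactly when $v(g)\ge Nv(t)$, which proves the claim.

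It follows that $W'\to\Spec B_0$ is proper. So $B=H^0(W,\cR)$ is finite over $B_0$, and $W'\to Y=\Spec B$ is proper and birational. The listed generators of $B_0$ vanish at $\fp$, so the closure of $\fp$ in $Y$ meets $V(t)$.

\emph{Step 3: cohomology.} Locally, $\cR/t\cR$ is spanned by the monomials of $\cR$ on which some $v_\alpha$ vanishes. By (\ref{values}), the fiber of $W'$ over $t=0$ is the reduced union of the surfaces
$$
\Sigma_\alpha=\Spec_{L_\alpha}\bigoplus_{k\ge0}\cO_{L_\alpha}\Bigl(-kE_{i(\alpha)}-\sum_\beta\ce{ks_{\alpha\beta}}\,p_{\alpha\beta}\Bigr).
$$
Adjacent surfaces meet in the line whose coordinate ring is spanned by the monomials with $a=ks$. Build this union one surface at a time, parents before children. The root contributes its structure sheaf. Each later $\Sigma_\beta$ contributes the ideal of the line in which it meets its parent. In either case the contribution is
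$$
\bigoplus_{k\ge0}\cO_{\bbP^1}(d_\beta(k)).
$$
Write $\Sigma'=\bigcup_{\alpha\in T'}\Sigma_\alpha$. Lemma \ref{slopes} now gives
$$
H^i(W,\cR/t\cR)=0\quad\text{for }i>0,\qquad H^0(W,\cR/t\cR)=H^0(\Sigma',\cO_{\Sigma'}).
$$
For $i>0$, the finitely generated $B$-module $H^i(W',\cO_{W'})$ is killed by a power of $t$, since $\fp$ is a rational singularity. By the vanishing just proved, $t$ acts surjectively on it. So it is zero, and $Y$ has rational singularities. Moreover $B/tB=H^0(\Sigma',\cO_{\Sigma'})$.

Since $\delta_\alpha>0$ on $T'$, the only complete curves in $\Sigma'$ are the zero sections. So the proper map $\Sigma'\to\Spec B/tB$ is an isomorphism outside one closed point. Hence, if $\xi\in V(t)$ has codimension two in $Y$, then $\cO_{Y,\xi}/(t)$ is regular or an ordinary node. Thus $\cO_{Y,\xi}$ is regular or a Du Val singularity of type $A$.

\emph{Step 4: descent.} The ring $B^G\subset R^\flat[1/\tau]$ has rational singularities, and has quotient singularities at the codimension two points of $V(\tau)$. Write $B^G=R^\flat[g_1/\tau^a,\dots,g_r/\tau^a]$ with $g_j\in R^\flat$. Since $\fp\subset tB$, we have $\fm_x^e\subset\tau B^G$. So $B^G=R^\flat[\fc/\tau^a]$ for the $\fm_x$-primary ideal
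$$
\fc=(\tau^a,g_1,\dots,g_r)+\fm_x^{ea}.
$$
This ideal is extended from $\cO_{X,x}$, and the blow-ups over $\cO_{X,x}$ and over $R^\flat$ have the same completed local rings at points over $x$. The required properties can be checked on these completions. By Step 2, the chart $\Spec B^G$ contains the strict transform of $C$.
\end{proof}

It remains to prove Lemma \ref{slopes}. The idea of cutting a rational graph along well-chosen slopes is suggested by the gluing theorems for L-spaces \cite{RR,HRRW}, and by N\'emethi's theorem that a normal surface singularity is rational exactly when its link is an L-space \cite{Ne}. We give a direct argument in terms of gaps.

Let $P\colon\bbZ_{>0}\to\bbZ$ be superadditive. The \emph{slope} of a point $(k,a)\in\bbZ_{>0}\times\bbZ$ is $a/k$, and the point is a \emph{gap} of $P$ if $a>P(k)$.

\begin{lem}\label{gaps}
If the slope of $y\in\bbZ_{>0}\times\bbZ$ is at least that of a gap $x$, then $y$ is a sum of gaps.
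\end{lem}

\begin{proof}
Let $k$ and $k'$ be the first coordinates of $x$ and $y$, and use induction on $k+k'$. We may assume that $y$ is not a gap, so $k\ne k'$. If $k'>k$, apply the inductive hypothesis to the gap $x$ and the point $y-x$. If $k'<k$, then $x-y$ is a gap by superadditivity, and its slope is at most that of $y$. Apply the inductive hypothesis to the gap $x-y$ and the point $y$.
\end{proof}

\begin{notation}[Labelings]
Consider a finite tree with horizontal and vertical edges, and with a superadditive function $P_\alpha\colon\bbZ_{>0}\to\bbZ$ at each vertex. Put $\iota(k,a)=(a,k)$ on a horizontal edge and $\iota(k,a)=(k,-a)$ on a vertical edge.

A \emph{labeling} consists of positive integers $k_\alpha$ and integers $a_{\alpha\beta}$ such that $(k_\beta,a_{\beta\alpha})=\iota(k_\alpha,a_{\alpha\beta})$ on every edge. Its \emph{excess} at $\alpha$ is $P_\alpha(k_\alpha)-\sum_\beta a_{\alpha\beta}$. Call $\alpha$ \emph{good} if for every $k\ge1$ some labeling has $k_\alpha=k$, excess at least $-1$ at $\alpha$, and non-negative excess elsewhere.

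Deleting an edge $\alpha\beta$ splits the tree into an $\alpha$-side and a $\beta$-side. A labeling of the $\alpha$-side is understood to include an arbitrary integer $a_{\alpha\beta}$. Let $\Gamma_{\alpha\beta}$ be the set of pairs $(k_\alpha,a_{\alpha\beta})$ arising from labelings of the $\alpha$-side with non-negative excess everywhere.

The set $\Gamma_{\alpha\beta}$ is closed under addition and under decreasing the second coordinate. For fixed $k_\alpha$ the second coordinate is bounded above: add the excesses at the vertices of the $\alpha$-side joined to $\alpha$ by vertical paths, and note that vertical labels cancel while horizontal labels are positive. If $\beta$ is good, then lowering $a_{\beta\alpha}$ by one in the defining labelings shows:
\begin{itemize}
\item[$(*)_{\beta\alpha}$] $\Gamma_{\beta\alpha}=\{(k,a):a\le Q(k)\}$ for a superadditive function $Q\colon\bbZ_{>0}\to\bbZ$, which is non-negative if the edge is horizontal.
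\end{itemize}
This condition depends only on the $\beta$-side.
\end{notation}

\begin{lem}\label{cross}
Assume that $\alpha$ is good and that $(*)_{\beta\alpha}$ holds. Then $\iota$ maps every gap of $Q$ into $\Gamma_{\alpha\beta}$, and $\beta$ is good.
\end{lem}

\begin{proof}
Let $(k',a')$ be a gap of $Q$, and set $(k,a)=\iota(k',a')$. Note that $k\ge1$. Take a labeling with $k_\alpha=k$ as in the definition of goodness, and write $a_0=a_{\alpha\beta}$.

Suppose that $a_0\le a$. On a vertical edge this gives $a'=-a\le-a_0\le Q(k')$. On a horizontal edge $Q$ is non-decreasing, and $a'=k\le Q(a_0)\le Q(a)=Q(k')$. Both are impossible for a gap. So $a_0>a$, and lowering $a_0$ to $a$ shows that $(k,a)\in\Gamma_{\alpha\beta}$.

Now take $a'=Q(k')+1$. Glue the resulting labeling of the $\alpha$-side to a labeling of the $\beta$-side realizing $(k',Q(k'))$, raising $a_{\beta\alpha}$ by one. This shows that $\beta$ is good.
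\end{proof}

\begin{proof}[Proof of Lemma \ref{slopes}]
Give $T$ the functions $P_\alpha(k)=kb_\alpha$.

\emph{Step 1: every vertex is good.} We use a computation sequence in the manner of Laufer \cite{La}. Fix $\alpha$ and put $i=i(\alpha)$. Consider cycles $Z\ge E$ with $H^1(W^*,\cO(-Z))=0$, beginning with $Z=E$. Any such cycle has $Z\cdot E_j^*\le1$ for all $j$.

If $Z\cdot E_j^*=1$ for some $j\ne i$, replace $Z$ by $Z+E_j$. This changes no cohomology group. In particular $Z$ stays below the divisor of a fixed non-zero section, so the process stops. At that point $Z\cdot E_j^*\le0$ for all $j\ne i$. Moreover $H^1(W^*,\cO(-Z-E_i))=0$, either because $Z\cdot E_i^*=1$ or by (\ref{lipman}), so we may start again from $Z+E_i$.

For each $k\ge1$ we thus obtain $Z=\sum k_jE_j\ge E$ with $k_i=k$, $Z\cdot E_i^*\le1$, and $Z\cdot E_j^*\le0$ for $j\ne i$. Label each vertex of $T_j$ by $k_j$. The total excess on $T_j$ is $-Z\cdot E_j^*$, and the vertical labels can be chosen to place it at any one vertex. So $\alpha$ is good.

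\emph{Step 2: removing a leaf.} Suppose that all vertices are good, and let $\beta$ be a leaf with neighbor $\alpha$. Assume that $\rho_\beta k-P_\beta(k)$ is non-negative and periodic for some $\rho_\beta\in\bbQ$. Call $\beta$ \emph{plain} if $P_\beta(k)=\fl{\rho_\beta k}$ for all $k$. Let $\sigma_\beta$ be the infimum of the slopes of the gaps of $P_\beta$. If $\beta$ is plain, then $\sigma_\beta=\rho_\beta$. Otherwise some gap has slope at most $\rho_\beta$, and by periodicity the infimum is attained. In both cases $\sigma_\beta$ is rational and $\sigma_\beta\le\rho_\beta$.

By Lemmas \ref{gaps} and \ref{cross}, $\iota$ maps every point of slope greater than $\sigma_\beta$ into $\Gamma_{\alpha\beta}$. If $\beta$ is not plain, the same holds for points of slope $\sigma_\beta$. On a horizontal edge $\sigma_\beta>0$: otherwise $P_\beta=0$, and $\Gamma_{\alpha\beta}$ would contain $(1,k)$ for every $k$.

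Set $\theta_\beta=1/\sigma_\beta$ if the edge is horizontal, and $\theta_\beta=-\sigma_\beta$ if it is vertical. Define
$$
\psi_\beta(k)=\begin{cases}\ce{\theta_\beta k}&\text{if $\beta$ is plain,}\\ \fl{\theta_\beta k}+1&\text{otherwise.}\end{cases}
$$
The previous paragraph shows that $(k,\psi_\beta(k)-1)\in\Gamma_{\alpha\beta}$ for all $k\ge1$. (If the edge is horizontal and $\psi_\beta(k)=1$, use $(*)_{\alpha\beta}$ instead.)

Delete $\beta$ and replace $P_\alpha$ by $P_\alpha-\psi_\beta$, which is again superadditive. Then $\alpha$ is good in the new tree. So is every other vertex: apply Lemma \ref{cross} repeatedly, moving away from $\alpha$, and observe that the sides not containing $\alpha$ are unchanged.

\emph{Step 3: the root.} Choose a $G$-fixed root $o$, and remove all other vertices, children before parents. When $\beta$ is reached, its function is
$$
P_\beta(k)=kb_\beta-\sum_{\gamma\text{ child of }\beta}\psi_\gamma(k).
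$$
So the assumption of Step 2 holds with $\rho_\beta=b_\beta-\sum_\gamma\theta_\gamma$. These data depend only on $\beta$ and its descendants, and are therefore $G$-invariant. For sufficiently divisible $k$, the number $\rho_\beta k-P_\beta(k)$ counts the non-plain children of $\beta$. In particular, the children of a plain vertex are plain. Let $T'$ be the subtree consisting of $o$ and the non-plain vertices.

Choose $o$ so that $T'$ is as small as possible. We claim that $\rho_o>0$. Since $o$ is good when it alone remains, $P_o(k)\ge-1$ for all $k$. Hence $\rho_o\ge0$, and if $\rho_o=0$ then $o$ has at most one non-plain child.

Suppose that $\rho_o=0$ and there is no such child. Take $s_{\alpha\beta}=\theta_\beta$ whenever $\alpha$ is the parent of $\beta$. Then all $\delta_\beta$ vanish, and (\ref{degree}) contradicts the negative definiteness of the intersection form.

Suppose that $\rho_o=0$ and $\beta$ is the only such child. Then $\beta$ is $G$-fixed. The function $P=P_o+\psi_\beta$ satisfies $\fl{\theta_\beta k}\le P(k)\le\theta_\beta k$. So if the root is moved to $\beta$, the vertex $o$ becomes plain, and the remaining non-root vertices keep their types. This makes $T'$ smaller, a contradiction. The claim follows.

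\emph{Step 4: the slopes.} For a plain vertex $\beta$ with parent $\alpha$, set $s_{\alpha\beta}=\theta_\beta$. Then $s_{\beta\alpha}=\rho_\beta$, which gives (2). For a non-plain vertex $\beta$ at distance $j$ from the root, set $s_{\alpha\beta}=\theta_\beta+\epsilon_j$, where the small positive rational numbers $\epsilon_1,\epsilon_2,\dots$ are chosen in this order. Then $s_{\beta\alpha}<\sigma_\beta\le\rho_\beta$. So $(k,\fl{ks_{\beta\alpha}})$ is never a gap, and the function
$$
P_\beta(k)-\fl{ks_{\beta\alpha}}-1
$$
is at least $-1$ and grows with positive slope. By Step 3 the same is true of $P_o(k)$.

For $k\ge1$, we obtain $d_\beta(k)$ from this function by replacing $\fl{\theta_\gamma k}+1$ with $\ce{(\theta_\gamma+\epsilon_{j+1})k}$ for each non-plain child $\gamma$. Each replacement costs at most $\epsilon_{j+1}k+1$, and costs nothing in any prescribed finite range of $k$ once $\epsilon_{j+1}$ is small. So for small $\epsilon_{j+1}$ we have $\delta_\beta>0$ and $d_\beta(k)\ge-1$ for all $k\ge1$. The case $k=0$ is immediate from the definition. This proves (1).
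\end{proof}

This completes the proof of Theorem \ref{three}. Together with Theorem \ref{examples}(2), applied to any completion of the variety constructed there, it gives Theorem \ref{main}.

\section{Questions}

We close with three questions which the proofs leave open.

\begin{question}
Does Theorem \ref{obstruction} remain true if $\cA|_{F_0}$ is only assumed to have a non-zero section?
\end{question}

By duality, one section already makes $H^n(F_0,\fl{kD})$ non-zero, so the cone $X$ itself is not rational at its special vertex. Our proof needs global generation because a base point of $\cA|_{F_0}$ can give rise to an $n$-dimensional component of a fiber of the graph over $Y$.

\begin{question}
Can the rationalification in Theorem \ref{three} always be chosen projective over $X$?
\end{question}

Every step of the construction is a blow-up or a normalization except the last, where a model over $X\setminus\Theta$ is glued to $U'$.

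\begin{question}
Is every normal variety with Du Bois singularities an open subset of a complete normal variety with Du Bois singularities?
\end{question}

The fourfold of Section 3 is a natural test case. Theorem \ref{obstruction} does not decide it, since $R^n\pi_*\cO_W$ need not vanish at a Du Bois point.

\end{document}
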